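\documentclass[journal,draftclsnofoot,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,array,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vs}{\mathbf{s}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\eqdef}{\triangleq}

\title{Explicit Order-Optimal Designs for Non-Adaptive Coin Weighing}
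\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Non-adaptive coin weighing, with applications to quantitative group
testing and to the adder channel, is studied. Among $n$ coins at most
$k$ are counterfeit, with arbitrary weights, and they are to be found
by weighing subsets that are fixed in advance. The optimal number of
weighings is known to be $\Theta(k\log n/\log k)$, by a probabilistic
argument, while the classical explicit designs use about $k\log n$.
Designs of the optimal order are constructed in deterministic
polynomial time for all $2\leq k\leq n$. A deterministic
polynomial-time decoder is provided, which recovers every assignment
of rational weights without error.
\end{abstract}

\section{Introduction}

\IEEEPARstart{F}{inding} a few counterfeit coins with a spring scale
is one of the oldest problems of combinatorial
search~\cite{SodSha63,ErdRen63}. There are $n$ coins, the weight of a
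genuine coin is known, and at most $k$ coins deviate from it. A
weighing reveals the total weight of a chosen subset. The same problem
arises in pooled testing, when a test counts the defective items in a
pool. It also arises in multiple-access communication, when the
receiver observes the sum of the binary signatures of the active
users. In these applications all the subsets are chosen before any
outcome is seen, that is, the design is \emph{non-adaptive}.

When all the counterfeit coins have the same known weight, an outcome
takes up to $k+1$ values. One therefore hopes to learn $\Omega(\log k)$
bits from each weighing. For $k=n$ this was achieved explicitly by
Lindstr\"om~\cite{Lin65} and by Cantor and Mills~\cite{CanMil66}. For
smaller $k$, the classical explicit designs come from Sidon-type sets
or binary BCH codes~\cite{Lin75,BarPloRom93}. They use about $k\log n$
weighings, and so they learn at most about one bit from each. Random
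designs gain the missing factor of $\log k$. This was shown
in~\cite{DyaRyk81,GreKuc00} for equal weights and in~\cite{ChoKim08}
for polynomially bounded weights. Finally, Bshouty and
Mazzawi~\cite{BshMaz15} proved that $O(k\log n/\log k)$ weighings
suffice for arbitrary real weights, which is optimal. These proofs
give neither a deterministic polynomial-time construction nor a
polynomial-time decoder.

Efficient algorithms were obtained by relaxing the problem.
In~\cite{Bsh09}, the optimal order was attained for equal weights by
an adaptive algorithm. In~\cite{BshMaz12}, a deterministic adaptive
algorithm with $O(k\log n/\log k+k\log\log k)$ weighings was given for
counterfeit coins that are heavier than the genuine ones, and
in~\cite{Cho13} the optimal order was attained for arbitrary weights
by a randomized adaptive algorithm. In~\cite{HahMul22}, a random
non-adaptive design with $O(k)$ tests and an efficient decoder was
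given for $k=n^{\vartheta}$, $0<\vartheta<1$. It recovers a random set
of defectives with high probability. To the best of our knowledge, the
explicit construction of an order-optimal non-adaptive design has
remained open, even for equal weights, for $k=\sqrt n$, and with no
demand on the decoding time.

We solve this problem with tools that also appear in the work of Wei and
Schwartz~\cite{WeiSch20} on coding over sets for DNA storage. They let
the \emph{choice} of a set of addresses carry information, and they
protect that set by BCH checks on its characteristic vector (for such
checks see also~\cite{DORS08}). They also handle integer-valued errors
by reducing modulo $p$ and calling a $p$-ary code. We likewise read
the outcomes modulo a prime $p=k^{\Omega(1)}$, and extract from them a
$p$-ary BCH syndrome of the weighted characteristic vector of the
counterfeit coins. The obstacle is that a $p$-ary parity-check matrix
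has entries other than $0$ and $1$, which a scale cannot realize. We
overcome it by storing each column of that matrix in the choice of a
set of addresses, at the cost of a constant factor in length. We
obtain the following results.
\begin{enumerate}
\item For all $2\leq k\leq n$, a non-adaptive design with
  $O(k\log n/\log k)$ weighings, which determines the counterfeit
  coins and their real weights, is constructed in deterministic
  $\poly(n)$ time (Theorem~\ref{thm:main}). Rational weights are
  decoded in deterministic polynomial time. The implied constants and
  exponents are absolute.
\item When $k\geq(\log n)^{\Omega(1)}$, each column of the design is
  computed in $\poly(k,\log n)$ time, and the same bound holds for
  decoding modulo $p$ (Corollary~\ref{cor:large}).
\item As special cases, we get explicit zero-error quantitative group
  testing schemes of optimal order for $k\leq n^{1-\varepsilon}$, and
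  explicit signature codes of rate $\Omega(\log k/k)$ for the adder
  channel (Section~\ref{sec:unit}).
\end{enumerate}
Table~\ref{tab:summary} places these results next to the earlier ones.

Several of our tools are borrowed. Passing from one variable to
several by means of the powers $x,x^h,x^{h^2},\ldots$ is familiar
from~\cite{ParVar05,GUV09,KedUma11}. Evaluating a polynomial at a
point of an extension field through a curve over a subfield is the
method of Bhargava \emph{et al.}~\cite{BGKM22}. Serving many requests
by disjoint lines is the idea of the Reed--Muller batch codes
of~\cite{IKOS04}. For small $k$ we use the expander-based composition
of Alon, Edmonds, and Luby~\cite{AEL95}.

Section~\ref{sec:prelim} sets up the model and collects the auxiliary
results. Section~\ref{sec:large} contains the main construction, which
applies when $\log n$ is at most polynomial in $k$.
Section~\ref{sec:small} reduces all the other cases to this one, and
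Section~\ref{sec:unit} treats the two applications.

\section{Preliminaries}
\label{sec:prelim}

We write $[n]\eqdef\{1,\ldots,n\}$ and
$\langle n\rangle\eqdef\{0,\ldots,n-1\}$. Logarithms without a
subscript are binary, $\F_q$ is the field with $q$ elements, and
$0^0=1$. A vector $\vz$ is \emph{$k$-sparse} if its support
$\supp(\vz)$ has at most $k$ elements. All our algorithms are
deterministic. We shall repeatedly use the fact that
\begin{equation}\label{eq:powersum}
\sum_{t\in\F_q}G(t)=0\qquad
\text{for every $G\in\F_q[T]$ with $\deg G\leq q-2$.}
\end{equation}

\subsection{The Weighing Model}

Throughout, $2\leq k\leq n$. Let $z_x$ be the weight of coin $x$ minus
the weight of a genuine coin, so that $\vz\in\R^n$ is $k$-sparse. A
list of $m$ weighings is a matrix $A\in\{0,1\}^{m\times n}$ whose rows
are the characteristic vectors of the weighed subsets. After the known
genuine weights are subtracted, the outcomes form the vector
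$\vy=A\vz$. We call $A$ an \emph{$(n,k)$-design} if $\vz\mapsto A\vz$
is injective on the $k$-sparse vectors of $\R^n$. The following bound
is well known.

\begin{proposition}\label{prop:lower}
If $A\in\{0,1\}^{m\times n}$ is injective on the $k$-sparse vectors of
$\{0,1\}^n$, then $m\geq k\log(n/k)/\log(k+1)$. If $A$ is an
$(n,k)$-design, then
\[ m\geq\frac{k\log n}{2\log(k+1)}. \]
\end{proposition}

\begin{IEEEproof}
In the first case every outcome lies in $\langle k+1\rangle$, so
$(k+1)^m\geq\binom nk\geq(n/k)^k$. In an $(n,k)$-design any $k$ columns
are linearly independent, so also $m\geq k\geq k\log k/\log(k+1)$.
Averaging the two bounds gives the claim.
\end{IEEEproof}

\begin{table*}
\centering
\caption{Numbers of weighings, up to constant factors. The last two
  columns indicate a deterministic polynomial-time choice of the
  weighings, and a polynomial-time decoder.}
\label{tab:summary}
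{\small\renewcommand{\arraystretch}{1.4}
\begin{tabular}{cccccc}
\hline\hline
Weights & Weighings & Ref. & Non-adaptive & Explicit & Decoder\\
\hline
equal, $k\leq n/2$ & $k\log(n/k)/\log k$ & \cite{GreKuc00} & yes & no & no\\
equal, $k\leq n/2$ & $k\log(n/k)/\log k$ & \cite{Bsh09} & no & yes & yes\\
equal, random set, $k=n^\vartheta$ & $k$ & \cite{HahMul22} & yes & no & yes\\
positive & $k\log n/\log k+k\log\log k$ & \cite{BshMaz12} & no & yes & yes\\
arbitrary & $k\log n/\log k$ & \cite{Cho13} & no & no & yes\\
arbitrary & $k\log n/\log k$ & \cite{BshMaz15} & yes & no & no\\
arbitrary & $k\log n$ & binary BCH & yes & yes & yes\\
\hline
arbitrary & $k\log n/\log k$ & Thm.~\ref{thm:main} & yes & yes & yes\\
\hline\hline
\end{tabular}}
\end{table*}

\subsection{Reduction Modulo a Prime}

For a prime $p$, we call $A\in\{0,1\}^{m\times n}$ an
\emph{$(n,k)_p$-design} if $\vz\mapsto A\vz$ is injective on the
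$k$-sparse vectors of $\F_p^n$. A \emph{decoder modulo $p$} is an
algorithm that inverts this map. As in~\cite{BshMaz15}, it is enough
to construct such matrices.

\begin{lemma}\label{lem:lift}
Every $(n,k)_p$-design $A$ is an $(n,k)$-design. Moreover, given
access to a decoder modulo $p$, every $k$-sparse $\vz\in\Q^n$ can be
recovered from $\vy=A\vz$ in time polynomial in $n$, $\log p$, and the
bit length of $\vy$.
\end{lemma}

\begin{IEEEproof}
A nonzero $2k$-sparse vector is a difference of two distinct
$k$-sparse vectors. Hence any set of at most $2k$ columns of $A$ is
linearly independent over $\F_p$. These columns have a maximal minor
that is not divisible by $p$, so they are independent over $\R$ as
well. This proves the first claim.

For the second claim, we may assume that $\vy\neq\mathbf 0$. After
scaling $\vy$ and $\vz$, we may also assume that the entries of $\vy$
are integers, of absolute value at most $Y$. Let $S=\supp(\vz)$. By
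Cramer's rule, $z_x=r_x/D$ for $x\in S$, where $D$ and $r_x$ are
integers, $p\nmid D$, and $0<|r_x|\leq k!\,Y$. Thus $\vz$ has a
$p$-adic expansion $\sum_{i\geq0}p^i\vz^{(i)}$, where each
$\vz^{(i)}\in\langle p\rangle^n$ is supported in $S$. Every $x\in S$
lies in the support of some $\vz^{(i)}$ with $i\leq\log_p(k!\,Y)$.

Put $\vy^{(0)}=\vy$ and $\vy^{(i+1)}=(\vy^{(i)}-A\vz^{(i)})/p$. By
induction, $\vy^{(i)}$ is an integer vector equal to
$A\sum_{l\geq i}p^{l-i}\vz^{(l)}$. The decoder therefore returns
$\vz^{(i)}$ on input $\vy^{(i)}\bmod p$. After
$\lfloor\log_p(k!\,Y)\rfloor+1$ rounds we know $S$, and Gaussian
elimination gives $\vz$.
\end{IEEEproof}

\subsection{Some Useful Codes and Graphs}

An irreducible polynomial of degree $a$ over $\F_p$ can be found in
$\poly(a,p)$ time~\cite{Sho90}. The next lemma is the syndrome
decoding of BCH codes~\cite{MacSlo78}, with the roots of the locator
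polynomial found by Berlekamp's algorithm~\cite{Ber70}.

\begin{lemma}\label{lem:bch}
Let $\K=\F_{p^a}$, and let $\vz$ be a $k$-sparse vector over $\F_p$
indexed by $\K\setminus\{0\}$. The power sums
$\sigma_j=\sum_xz_xx^j$, $j\in\langle2k\rangle$, determine $\vz$. Its
nonzero entries and their positions can be computed from these sums in
$\poly(k,a,p)$ time.
\end{lemma}

We also need a standard consequence of spectral expansion.

\begin{lemma}\label{lem:graph}
Let $N$ be a perfect square and $0<\lambda<1$. Let $\Delta=8^l$, where
$l$ is the least integer with $(5\sqrt2/8)^l\leq\lambda$. In
$\poly(N,\Delta)$ time one can construct a $\Delta$-regular bipartite
multigraph, with $N$ vertices on each side, that has the following
property. For every set $U$ of at least $N/2$ left vertices, at most
$4\lambda^2N$ right vertices have fewer than $\Delta/4$ edges to $U$.
\end{lemma}

\begin{IEEEproof}
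The Margulis--Gabber--Galil graph is an explicit $8$-regular
multigraph on $N$ vertices whose nontrivial eigenvalues have absolute
value at most $5\sqrt2$ (see~\cite[Sec.~8]{HLW06}). Take the bipartite
double cover of its $l$th power, and let $W$ be the biadjacency matrix
divided by $\Delta$. Write the characteristic vector of $U$ as
$(|U|/N)\mathbf 1+\vf$. Then $\vf\perp\mathbf 1$ and
$\|\vf\|^2\leq N/4$, so $\|W\vf\|^2\leq\lambda^2N/4$. A right vertex
with fewer than $\Delta/4$ edges to $U$ contributes more than $1/16$
to $\|W\vf\|^2$.
\end{IEEEproof}

\section{$(n,k)$-Designs for Large $k$}
\label{sec:large}

This section deals with the case $\log n\leq k^C$, where $C$ is an
arbitrary constant. We first show how a subset of $\F_p^d$ can stand
in for a weighted collection of points over an extension field. We
then express each column of a BCH parity-check matrix by a few such
collections.

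\subsection{Sets with Prescribed Moments}

Let $h,s\geq2$ and $d\geq3$ be integers, let $p>sdh$ be a prime, and
let $q=p^s$. The \emph{moment vector} of a point
$\vu=(u_1,\ldots,u_d)\in\F_q^d$ is
\[
\mu(\vu)\eqdef\bigl(u_1^{e_1}\cdots u_d^{e_d}\bigr)_{\ve\in\langle h\rangle^d}.
\]
For a set $B\subseteq\F_p^d$, let
$\mu(B)\eqdef\sum_{\vv\in B}\mu(\vv)$. This is a syndrome of the
characteristic vector of $B$. Fix $\omega$ with $\F_q=\F_p(\omega)$,
and let $\pi:\F_q\to\F_p$ give the coefficient of $1$ in the basis
$1,\omega,\ldots,\omega^{s-1}$. The map $\pi$ is $\F_p$-linear and
fixes $\F_p$. We apply it to vectors entrywise.

The first lemma moves a point from $\F_q^d$ to $\F_p^d$,
following~\cite{BGKM22}.

\begin{lemma}\label{lem:curve}
For every $\vu\in\F_q^d$ and $w\in\F_q$ there are points
$\vv_\xi\in\F_p^d$ and weights $w_\xi\in\F_p$, indexed by
$\xi\in\F_p$, such that
\[ \pi\bigl(w\,\mu(\vu)\bigr)=\sum_{\xi\in\F_p}w_\xi\,\mu(\vv_\xi). \]
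\end{lemma}

\begin{IEEEproof}
Write $\vu=\gamma(\omega)$, where $\gamma$ is a $d$-tuple of
polynomials over $\F_p$ of degree less than $s$. Each entry of
$\mu(\gamma(T))$ is a polynomial over $\F_p$ of degree at most
$(s-1)d(h-1)<p$. Let $L_\xi$, $\xi\in\F_p$, be the Lagrange basis for
interpolation on $\F_p$. Then
\[ \mu(\vu)=\sum_{\xi\in\F_p}L_\xi(\omega)\,\mu(\gamma(\xi)). \]
The vectors $\mu(\gamma(\xi))$ have entries in $\F_p$. Hence we may
take $\vv_\xi=\gamma(\xi)$ and $w_\xi=\pi(wL_\xi(\omega))$.
\end{IEEEproof}

The second lemma removes the weights, by the disjoint-lines argument
of~\cite{IKOS04}.

\begin{lemma}\label{lem:lines}
Let $\vv_1,\ldots,\vv_r\in\F_p^d$, not necessarily distinct, and let
$w_1,\ldots,w_r\in\F_p$. If $r\leq p^{d-3}$, then there is a set
$B\subseteq\F_p^d$ with $\mu(B)=\sum_{i=1}^rw_i\,\mu(\vv_i)$.
\end{lemma}

\begin{IEEEproof}
A \emph{punctured line at $\vv$} is a line of $\F_p^d$ through $\vv$,
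with $\vv$ removed. The restriction of an entry of $\mu$ to a line has
degree at most $d(h-1)\leq p-2$. By~\eqref{eq:powersum}, every
punctured line $P$ at $\vv$ satisfies $\mu(P)=-\mu(\vv)$.

Let $w_i'\in\langle p\rangle$ be congruent to $-w_i$ modulo $p$. For
each $i$ we select $w_i'$ punctured lines at $\vv_i$, one at a time,
keeping all the selected lines pairwise disjoint. At any moment at
most $r(p-1)^2<p^{d-1}$ points have been used. The punctured lines at
$\vv_i$ are pairwise disjoint, and there are
$(p^d-1)/(p-1)\geq p^{d-1}$ of them. So one of them contains no used
point, and the selection can be completed. The union $B$ of the
selected lines satisfies
$\mu(B)=-\sum_iw_i'\mu(\vv_i)=\sum_iw_i\mu(\vv_i)$.
\end{IEEEproof}

\begin{corollary}\label{cor:set}
Let $\vs=\sum_{i=1}^rw_i\,\mu(\vu_i)$, where $\vu_i\in\F_q^d$,
$w_i\in\F_q$, and $r\leq p^{d-4}$. If all the entries of $\vs$ lie in
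$\F_p$, then a set $B\subseteq\F_p^d$ with $\mu(B)=\vs$ can be
computed from the $\vu_i$ and $w_i$ in $\poly(p^d)$ time.
\end{corollary}

\begin{IEEEproof}
We have $\vs=\pi(\vs)=\sum_i\pi(w_i\mu(\vu_i))$.
Lemma~\ref{lem:curve} turns this into a sum over at most $p^{d-3}$
weighted points of $\F_p^d$, to which Lemma~\ref{lem:lines} applies.
The interpolation and the greedy selection both take $\poly(p^d)$
time.
\end{IEEEproof}

\subsection{Explicit Construction}

Given $n$ and $k$, we choose the following parameters.
\begin{itemize}
\item $h\eqdef\lceil(2k)^{1/6}\rceil\geq2$ and
  $a_0\eqdef\lceil\log_hn\rceil+4$.
\item $c\eqdef\lfloor\log_ha_0\rfloor$, $b\eqdef\lceil a_0/h^c\rceil$,
  and $a\eqdef bh^c$. Thus $a_0\leq a\leq2a_0$ and $a\leq h^{c+1}$.
\item $s\eqdef c+2$ and $d\eqdef c+6$. The prime $p$ is the least one
  exceeding $sdh$, so $p\leq2sdh$. As before $q=p^s$, and now
  $q=p^{d-4}$.
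\item $E\in\F_p[T]$ is irreducible of degree $a$, and
  $\K\eqdef\F_p[T]/(E)$. The class of $T$ in $\K$ is denoted by
  $\theta$. For $x\in\K$, we let $f_x\in\F_p[T]$ be the polynomial of
  degree less than $a$ with $f_x(\theta)=x$.
\end{itemize}
Since $n\leq h^a<p^a$, base-$p$ expansion identifies the coins with
distinct nonzero elements of $\K$. Note that $a>s$, because $a\geq5$
when $c\leq2$, and $a\geq2^c>c+2$ when $c\geq3$. Hence $E$ has no root
in $\F_q$. For $G\in\F_p[T]$ and $x\in\K$ we may therefore define
\[
\Psi(G)\eqdef\sum_{t\in\F_q}\frac{G(t)}{E(t)},\qquad
\psi(x)\eqdef\Psi(f_x).
\]
The next lemma lets us compute in the large field $\K$ by summing over
the small field $\F_q$.

\begin{lemma}\label{lem:psi}
The map $\psi$ is $\F_p$-linear and takes values in $\F_p$.
Furthermore:
\begin{enumerate}
\item $\Psi(G)=\psi(G(\theta))$ for every $G\in\F_p[T]$ with $\deg G<q$;
\item the map $x\mapsto(\psi(\theta^ix))_{i\in\langle a\rangle}$ is a
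  linear bijection from $\K$ to $\F_p^a$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Linearity is clear. Since $t\mapsto t^p$ permutes $\F_q$, we have
$\Psi(G)^p=\Psi(G)$, and so $\Psi(G)\in\F_p$.

If $\deg G<q$, then $G=HE+f_{G(\theta)}$ with $\deg H\leq q-2$. The
first claim now follows from~\eqref{eq:powersum}.

If $\psi$ were identically zero, the first claim would give
$\sum_tt^i/E(t)=0$ for all $i\in\langle q\rangle$. This is impossible,
since the Vandermonde matrix on $\F_q$ is invertible. For $x\neq0$ the
elements $\theta^ix$, $i\in\langle a\rangle$, form a basis of $\K$, so
$\psi$ cannot vanish on all of them. This proves the second claim.
\end{IEEEproof}

For a coin $x$, an element $t\in\F_q$, and $\beta\in\langle b\rangle$,
define
\begin{align*}
\vu_x(t)&\eqdef\bigl(f_x(t),f_{x^h}(t),\ldots,f_{x^{h^5}}(t),\;
  t,t^h,\ldots,t^{h^{c-1}}\bigr)\in\F_q^d,\\
\vs_{x,\beta}&\eqdef\sum_{t\in\F_q}\frac{t^{\beta h^c}}{E(t)}\,\mu(\vu_x(t)).
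\end{align*}
When $c=0$, only the first six coordinates of $\vu_x(t)$ are present.
The vectors $\vs_{x,\beta}$ together list the coordinates of the BCH
column $(x^j)_j$, in the following sense.

\begin{lemma}\label{lem:column}
Let $\ve=(j_0,\ldots,j_5,i_0,\ldots,i_{c-1})\in\langle h\rangle^d$, and put
\begin{equation}\label{eq:ij}
j=\sum_{l=0}^5j_lh^l,\qquad i=\beta h^c+\sum_{l=0}^{c-1}i_lh^l.
\end{equation}
Then the entry of $\vs_{x,\beta}$ at $\ve$ equals
$\psi(\theta^ix^j)$. In particular, it lies in $\F_p$.
\end{lemma}

\begin{IEEEproof}
The entry is $\Psi(G)$, where
$G=T^i\prod_{l=0}^5(f_{x^{h^l}})^{j_l}$. We have
$G(\theta)=\theta^ix^j$. Since $i<a$ and $p>6h$,
\[ \deg G\leq(a-1)\bigl(1+6(h-1)\bigr)<6ha\leq6h^{c+2}<p^{c+2}=q. \]
Lemma~\ref{lem:psi} completes the proof.
\end{IEEEproof}

Each $\vs_{x,\beta}$ is a sum of $q=p^{d-4}$ weighted moment vectors,
and its entries lie in $\F_p$. Corollary~\ref{cor:set} therefore
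produces a set $B_{x,\beta}\subseteq\F_p^d$ with
\begin{equation}\label{eq:B}
\mu(B_{x,\beta})=\vs_{x,\beta}.
\end{equation}

\begin{theorem}\label{thm:alg}
Let $A$ be the binary matrix defined as follows:
\begin{enumerate}
\item the columns are indexed by the coins, and the rows by the pairs
  $(\beta,\vv)\in\langle b\rangle\times\F_p^d$;
\item the entry in row $(\beta,\vv)$ and column $x$ is $1$ if and only
  if $\vv\in B_{x,\beta}$.
\end{enumerate}
Then $A$ is an $(n,k)_p$-design, and its number of rows satisfies
\[ m\leq2816\,(2sd)^d\cdot\frac{k\log n}{\log k}. \]
\end{theorem}

\begin{IEEEproof}
We begin by counting the rows. We have
\[ m=bp^d\leq(2sd)^d\,bh^{c+6}=(2sd)^d\,ah^6. \]
Here $h\leq2(2k)^{1/6}$, so $h^6\leq128k$. Also
$\log h\geq\frac16\log k$ and $n\geq k$, so
\[ a\leq2\Bigl(\frac{6\log n}{\log k}+5\Bigr)\leq\frac{22\log n}{\log k}. \]
The bound on $m$ follows.

It remains to give a decoder modulo $p$. Let $\vz\in\F_p^n$ be
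$k$-sparse, let $\vy=A\vz$ over $\F_p$, and let
$\sigma_j=\sum_xz_xx^j\in\K$.

\textbf{Step 1:} For each $\beta\in\langle b\rangle$, compute
$\sum_{\vv}y_{\beta,\vv}\,\mu(\vv)$. By~\eqref{eq:B},
\[
\sum_{\vv\in\F_p^d}y_{\beta,\vv}\,\mu(\vv)
=\sum_xz_x\,\mu(B_{x,\beta})=\sum_xz_x\,\vs_{x,\beta}.
\]
By Lemma~\ref{lem:column} and the linearity of $\psi$, the entry of
this vector at $\ve$ is $\psi(\theta^i\sigma_j)$, with $i$ and $j$ as
in~\eqref{eq:ij}.

\textbf{Step 2:} As $(\beta,\ve)$ varies, $(i,j)$ runs over all of
$\langle a\rangle\times\langle h^6\rangle$. For each $j$, invert the
bijection of Lemma~\ref{lem:psi} to obtain $\sigma_j$.

\textbf{Step 3:} Since $h^6\geq2k$, the sums
$\sigma_0,\ldots,\sigma_{2k-1}$ are now known. Recover $\vz$ by
Lemma~\ref{lem:bch}.
\end{IEEEproof}

\begin{corollary}\label{cor:large}
Fix a constant $C\geq2$. For all $2\leq k\leq n$ with
$\log n\leq k^C$, there is an $(n,k)_p$-design with
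$O_C(k\log n/\log k)$ rows, for a prime $p=O_C(k^{1/6})$. Computing any
one column, and decoding modulo $p$, both take $\poly(k,\log n)$ time.
\end{corollary}

\begin{IEEEproof}
We have $h^c\leq a_0\leq k^C+5\leq(2k)^C\leq h^{6C}$, so $c\leq6C$.
Thus $s$ and $d$ are bounded in terms of $C$, and
Theorem~\ref{thm:alg} gives the number of rows $m$. A column requires
$\poly(m)$ operations in $\K$ and $\F_q$, and $b$ applications of
Corollary~\ref{cor:set}. Steps~1 and~2 of the decoder are linear
algebra over $\F_p$ in dimension at most $m$, and Step~3 takes
$\poly(k,a,p)$ time.
\end{IEEEproof}

\section{$(n,k)$-Designs for Small $k$}
\label{sec:small}

When $\log n$ is superpolynomial in $k$, the factor $(2sd)^d$ in
Theorem~\ref{thm:alg} is unbounded. In this section we give every coin
$N$ short addresses, of total length $O(\log n)$, and apply
Corollary~\ref{cor:large} to each of the $N$ address spaces.

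Let $\kappa\eqdef\lceil\log(2k)\rceil$, and let $\Delta$ be the degree
in Lemma~\ref{lem:graph} for $\lambda^2=1/(400k)$. Then
$8\leq\Delta\leq k^{O(1)}$. Hence there is an absolute constant
$C_0\geq2$ such that
\begin{equation}\label{eq:C0}
301\,k\kappa\Delta\leq k^{C_0}\qquad\text{for all }k\geq2.
\end{equation}
We use the alphabets $\Gamma\eqdef\{0,1\}^{\kappa\Delta}$ and
$\Sigma\eqdef\{0,1\}^{301\kappa}$.

\subsection{Addresses with Few Collisions}

We find a short code by exhaustive search and lengthen it by the
composition of~\cite{AEL95}. This composition was used
in~\cite{JMST25} to transfer list-decoding properties of a short code.
The property that we transfer is lossless expansion.

\begin{lemma}\label{lem:inner}
In $2^{O(k\kappa\Delta)}$ time one can find a map
$\phi=(\phi_1,\ldots,\phi_\Delta):\Gamma\to\Sigma^\Delta$ such that
every $R\subseteq\Gamma$ with $|R|\leq2k$ satisfies
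\begin{equation}\label{eq:inner}
\sum_{i=1}^\Delta\bigl(|R|-|\phi_i(R)|\bigr)\leq\frac{\Delta|R|}{100}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Identify $\Sigma^\Delta$ with the field of order $2^{301\kappa\Delta}$,
and $\Gamma$ with a subset of this field. Let $\phi$ be a uniformly
random polynomial of degree less than $2k$. For a fixed $R$ of size
$r$, where $1\leq r\leq2k$, the $r\Delta$ symbols $\phi_i(\alpha)$,
$\alpha\in R$, are independent and uniform. Expose them one at a time.
The left side of~\eqref{eq:inner} counts the symbols that repeat an
earlier symbol with the same index $i$. Each symbol does so with
conditional probability at most $2k/|\Sigma|\leq2^{-300\kappa}$. Thus
\eqref{eq:inner} fails for $R$ with probability at most
\[ 2^{r\Delta}\bigl(2^{-300\kappa}\bigr)^{r\Delta/100}\leq|\Gamma|^{-2r}. \]
Since $\sum_{r\geq1}|\Gamma|^r|\Gamma|^{-2r}<1$, some polynomial is
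good for all $R$. We find it by testing every polynomial against every
$R$.
\end{IEEEproof}

\begin{proposition}\label{prop:addresses}
Suppose that $\log n>k^{C_0}$. In $\poly(n)$ time one can construct
maps $\ad_1,\ldots,\ad_N:[n]\to\Sigma^\Delta$, where
$N\leq16\log n/(\kappa\Delta)$, such that every $S\subseteq[n]$ with
$|S|\leq2k$ satisfies
\begin{equation}\label{eq:collisions}
\bigl|\{(x,v)\in S\times[N]:\ad_v(x)\in\ad_v(S\setminus\{x\})\}\bigr|
\leq\frac{N|S|}{10}.
\end{equation}
\end{proposition}

\begin{IEEEproof}
Let $N$ be the least perfect square that is at least
$4\log n/(\kappa\Delta)$. The latter number exceeds $1$, so
$N\leq16\log n/(\kappa\Delta)$, and $n^4\leq|\Gamma|^N\leq n^{16}$.
Greedily choose words $o(1),\ldots,o(n)\in\Gamma^N$ at pairwise Hamming
distance at least $N/2$. This is possible because $|\Gamma|\geq16$, so
each chosen word excludes at most
$2^N|\Gamma|^{N/2}\leq|\Gamma|^{3N/4}$ words.

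Take the graph of Lemma~\ref{lem:graph}, with each side indexed by
$[N]$, and order the edges at every vertex. If $e$ is the $i$th edge
at the left vertex $u$, then coin $x$ places the symbol
$\phi_i(o_u(x))$ on $e$. Let $\ad_v(x)$ be the list of the symbols that
$x$ places on the edges at the right vertex $v$.
By~\eqref{eq:C0}, the whole construction takes $\poly(n)$ time.

Fix $S$. For each $v$, let $\rho_v$ be a permutation of $S$ whose
cycles are the fibers of $\ad_v$ on $S$. The left side
of~\eqref{eq:collisions} is the number $M$ of pairs $(x,v)$ with
$\rho_v(x)\neq x$. Let $J$ be the number of pairs $(x,e)$, where
$x\in S$ and $e$ is an edge with ends $u$ and $v$, such that
\[ o_u(x)\neq o_u(\rho_v(x)). \]
We bound $J$ from both sides.

For distinct $x,x'\in S$, call $v$ \emph{bad for $(x,x')$} if it has
fewer than $\Delta/4$ edges to $\{u:o_u(x)\neq o_u(x')\}$. By
Lemma~\ref{lem:graph}, there are at most $4\lambda^2N|S|^2\leq N|S|/50$
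triples $(x,x',v)$ in which $v$ is bad for $(x,x')$. A pair $(x,v)$
counted by $M$ contributes at least $\Delta/4$ to $J$, unless $v$ is
bad for $(x,\rho_v(x))$. Therefore
\begin{equation}\label{eq:Jlow}
J\geq\frac\Delta4\Bigl(M-\frac{N|S|}{50}\Bigr).
\end{equation}

Now fix a left vertex $u$. For $\alpha\in\Gamma$, let $w(\alpha)$ be
the number of $x\in S$ with $o_u(x)=\alpha$. For each integer
$\tau\geq1$, let $R_\tau=\{\alpha:w(\alpha)\geq\tau\}$. Then
$|R_\tau|\leq2k$ and $\sum_\tau|R_\tau|=|S|$. Let $e$ be the $i$th edge
at $u$, and let $v$ be its other end. In each fiber of $\phi_i$ mark
one symbol of largest weight $w$, and call $x\in S$ \emph{marked} if
$o_u(x)$ is marked. The number of marked coins is
$\sum_\tau|\phi_i(R_\tau)|$, so the number of unmarked coins is
\[ \sum_{\tau\geq1}\bigl(|R_\tau|-|\phi_i(R_\tau)|\bigr). \]
Since $\ad_v(x)=\ad_v(\rho_v(x))$, the symbols $o_u(x)$ and
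$o_u(\rho_v(x))$ lie in the same fiber of $\phi_i$. If they differ,
then $x$ or $\rho_v(x)$ is unmarked. As $\rho_v$ is a permutation, the
edge $e$ contributes to $J$ at most twice the number of unmarked
coins. Sum over $i$, apply~\eqref{eq:inner} to each $R_\tau$, and then
sum over $u$. This gives
\begin{equation}\label{eq:Jup}
J\leq\frac{2\Delta N|S|}{100}.
\end{equation}
Together, \eqref{eq:Jlow} and~\eqref{eq:Jup} yield
$M\leq(\frac8{100}+\frac1{50})N|S|=N|S|/10$.
\end{IEEEproof}

\subsection{Explicit Construction}

Assume that $\log n>k^{C_0}$. The construction has two ingredients.
\begin{itemize}
\item The maps $\ad_1,\ldots,\ad_N$ of Proposition~\ref{prop:addresses}.
\item An $(n_0,k)_p$-design $A_0$ from Corollary~\ref{cor:large}, with
  $n_0=2^{301\kappa\Delta}$ columns indexed by $\Sigma^\Delta$. The
  corollary applies with $C=C_0$, since $n_0\geq k$ and, by
  \eqref{eq:C0}, $\log n_0\leq k^{C_0}$.
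\end{itemize}

\begin{theorem}\label{thm:small}
Let $A$ be the matrix whose column $x$ is the concatenation of the
columns $\ad_1(x),\ldots,\ad_N(x)$ of $A_0$. Then $A$ is an
$(n,k)_p$-design with $O(k\log n/\log k)$ rows. It can be constructed,
and decoded modulo $p$, in $\poly(n)$ time.
\end{theorem}

\begin{IEEEproof}
The number of rows is $N\cdot O(k\log n_0/\log k)$, and
$N\log n_0\leq16\cdot301\log n$. Since $n_0\leq n$, the construction
takes $\poly(n)$ time.

Let $\vz\in\F_p^n$ be $k$-sparse. We decode by iterated majority
votes, as is usual in expander-based sparse recovery
(e.g.,~\cite{Ind08}).

\textbf{Step 1:} The $v$th block of $A\vz$ is $A_0\zeta_v$, where
\[ \zeta_v(\alpha)\eqdef\sum_{x:\,\ad_v(x)=\alpha}z_x,
   \qquad\alpha\in\Sigma^\Delta. \]
Each $\zeta_v$ is $k$-sparse, so the decoder of $A_0$ recovers it.

\textbf{Step 2:} For each $x\in[n]$, let $\hat z_x$ be the value taken
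by $\zeta_v(\ad_v(x))$ for more than $N/2$ indices $v$. If there is no
such value, let $\hat z_x=0$.

Put $Z=\supp(\vz)$. We claim that
$|\supp(\vz-\hat\vz)|\leq|Z|/2$. This is clear if $Z$ is empty.
Otherwise, suppose that the claim fails, and choose
$X\subseteq\supp(\vz-\hat\vz)$ of size $\lfloor|Z|/2\rfloor+1\leq|Z|$.
The set $S=Z\cup X$ satisfies $|S|\leq2k$ and $|S|<3|X|$. For each
$x\in X$ there are at least $N/2$ indices $v$ with
$\zeta_v(\ad_v(x))\neq z_x$, and for each such $v$ we have
$\ad_v(x)\in\ad_v(Z\setminus\{x\})$. So the left side
of~\eqref{eq:collisions} is at least $N|X|/2>N|S|/6$, a contradiction.

\textbf{Step 3:} Subtract the contribution of $\hat\vz$ from every
$\zeta_v$, and repeat Step~2 with $\vz-\hat\vz$ in place of $\vz$.
After $\lfloor\log k\rfloor+1$ rounds the residual vector is zero, and
$\vz$ is the sum of the estimates.
\end{IEEEproof}

The two constructions together cover all the parameters.

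\begin{theorem}\label{thm:main}
For all $2\leq k\leq n$, an $(n,k)$-design $A$ with
\[ O\Bigl(\frac{k\log n}{\log k}\Bigr) \]
rows can be constructed in deterministic $\poly(n)$ time. This number
of rows is optimal up to an absolute constant factor. Every $k$-sparse
$\vz\in\Q^n$ can be recovered from $A\vz$ deterministically, in time
polynomial in $n$ and the bit length of $A\vz$.
\end{theorem}

\begin{IEEEproof}
If $\log n\leq k^{C_0}$, use Corollary~\ref{cor:large} with $C=C_0$.
Otherwise, use Theorem~\ref{thm:small}. In both cases
Lemma~\ref{lem:lift} gives an $(n,k)$-design and its decoder.
Optimality is Proposition~\ref{prop:lower}.
\end{IEEEproof}

\begin{remark}
The constant in Theorem~\ref{thm:main} is very large, mainly because of
the factor $(2sd)^d$. The improvement over binary BCH codes is
therefore an asymptotic one.
\end{remark}

\section{Quantitative Group Testing and the Adder Channel}
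\label{sec:unit}

In quantitative group testing, $\vz$ is the characteristic vector of a
set of at most $k$ defective items, and each test reports the number
of defectives in a pool. Such a vector is determined by its residue
modulo $p$, so one call to the decoder modulo $p$ suffices.

\begin{corollary}\label{cor:qgt}
Let $0<\varepsilon<1$ and $2\leq k\leq n^{1-\varepsilon}$. There is a
non-adaptive scheme that identifies every set of at most $k$
defectives, is constructed and decoded in deterministic $\poly(n)$
time, and uses a number of tests within a factor $O(1/\varepsilon)$ of
the minimum. For $k=\lfloor n^\vartheta\rfloor$ with $0<\vartheta<1$
fixed, it uses $O(k)$ tests.
\end{corollary}

\begin{IEEEproof}
Compare Theorem~\ref{thm:main} with the first bound of
Proposition~\ref{prop:lower}, using $\log(n/k)\geq\varepsilon\log n$.
\end{IEEEproof}

\begin{remark}
For equal weights and $k=n^{1-o(1)}$, the optimal number of weighings
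is $o(k)$~\cite{GreKuc00}. Our designs do not attain it, because they
handle arbitrary weights and so have at least $k$ rows. We leave open
the explicit construction of order-optimal equal-weight designs when
$n/k\to\infty$ and $k=n^{1-o(1)}$.
\end{remark}

In the adder channel, each of $n$ users owns a signature in
$\{0,1\}^m$, and the receiver observes the integer sum of the
signatures of at most $k$ active users. The \emph{rate} of the code is
$(\log n)/m$. The classical explicit codes have rate about
$1/k$~\cite{Lin75,BarPloRom93}, while random codes reach
$\Omega(\log k/k)$~\cite{DyaRyk81}.

\begin{corollary}\label{cor:adder}
For all $2\leq k\leq n$, a binary code of size $n$ and rate
$\Omega(\log k/k)$, in which distinct multisets of at most $k$
codewords have distinct integer sums, can be constructed in
deterministic $\poly(n)$ time. The multiset can be recovered from its
sum in deterministic $\poly(n)$ time.
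\end{corollary}

\begin{IEEEproof}
Take the columns of the matrix in Theorem~\ref{thm:main}. The
multiplicities of a multiset of at most $k$ columns form a $k$-sparse
integer vector $\vz$, and the sum of the multiset is $A\vz$.
\end{IEEEproof}

\end{document}
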